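\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\buil}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\bc}{\mathrm{bc}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\st}{\mathrm{st}}
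\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Lifting representations to the Iwahori block]{Lifting representations of $p$-adic groups to the Iwahori block by cyclic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a quasi-split reductive group $\bG$ over a $p$-adic field $F$, with $p$ good for $\bG$, we show that every irreducible representation of $\bG(F)$ has an iterated cyclic base change with an Iwahori-fixed vector. This extends Henniart's theorem for $\GL(n)$ and covers all types when $p\geq 7$. Base change is defined by Shintani's identity, and no theory of $L$-packets is assumed. At bad primes we reach the same conclusion for pure representations, provided that base change is compatible with Fargues--Scholze parameters; the main ingredient is an unconditional bound on depth along $\Z_p$-extensions. We deduce Harris's conjecture that, given a theory of stable base change, no pure supercuspidal representation is incorrigible.
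\end{abstract}

\maketitle

\section{Introduction}

The restriction of a Langlands parameter to inertia has finite solvable image, so it becomes trivial over a tower of cyclic extensions. The counterpart of this fact for representations of a $p$-adic group is much less evident. For $\GL(n)$ it is a theorem of Henniart \cite{Henniart}: after finitely many cyclic base changes, every irreducible representation has an Iwahori-fixed vector. This was an essential input to the proofs of the local Langlands correspondence for $\GL(n)$, and Scholze later gave a geometric proof of it \cite{Scholze2013}.

Harris asked for the analogue for a general reductive group \cite{Harris2018,Harris2022}. Assuming a theory of stable cyclic base change, he calls a supercuspidal representation \emph{incorrigible} if its base change along every tower has a supercuspidal member. He conjectures that no \emph{pure} supercuspidal representation of a non-toral group is incorrigible and, more precisely, that along some tower every member has an Iwahori-fixed vector. For classical groups he sketches a proof using standard $L$-functions. In characteristic $p$, Gan, Harris and Sawin proved the conjecture for compactly induced representations, given a base change compatible with Genestier--Lafforgue parameters \cite[\S10]{GHS}. Their argument uses automorphic forms on the projective line and has no evident analogue over $\mathbb{Q}_p$.

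Types suggest a local approach. If $E/F$ is cyclic with group $\Gamma$, then $\bG(F)$ is the fixed-point subgroup $\bG(E)^\Gamma$. Latham and Nevins \cite{LathamNevins} and Bourgeois and Nevins \cite{BourgeoisNevins} relate the semisimple characters of a fixed-point subgroup to the $\Gamma$-stable ones of the ambient group. The latter paper predicts that base change acts on them by composition with the norm. In this paper we establish enough of this prediction to extend Henniart's theorem to all quasi-split groups in good residual characteristic.

To each irreducible representation $\pi$ of $\bG(F)$ and each cyclic extension $E/F$ we attach a finite nonempty set $\BC_{E/F}(\pi)$ of irreducible representations of $\bG(E)$ (Definition~\ref{def:bc}). For supercuspidal $\pi$, it consists of the representations that occur in Shintani's identity for the stable part of the character of $\pi$. Our main theorem is unconditional.

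\begin{theorem*}[Theorem \ref{th:main}]
Let $\bG$ be a quasi-split connected reductive group over a finite extension $F$ of $\mathbb{Q}_p$, with $p$ good for $\bG$. For every irreducible smooth representation $\pi_0$ of $\bG(F)$ there exist cyclic extensions $F=F_0\subset F_1\subset\dots\subset F_n$ and representations $\pi_{i+1}\in\BC_{F_{i+1}/F_i}(\pi_i)$ such that $\pi_n$ has a nonzero Iwahori-fixed vector.
\end{theorem*}

The group may be wildly ramified and $p$ may divide the order of the Weyl group. Thus the theorem includes representations that do not arise from Yu's construction.

For the remaining primes we have a second unconditional result. For any $p$, the base changes of a supercuspidal representation of a split simply connected group along a totally ramified $\Z_p$-extension have members of bounded depth (Theorem~\ref{th:bounded}). This lets us pass to characteristic $p$ and apply \cite{GHS}. Together the two results give Harris's conjecture.

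\begin{theorem*}[Theorem \ref{th:harris}]
Suppose given a theory of stable base change (Definition~\ref{def:theory}). If $p$ is bad for $\bG$, suppose also that it is compatible with Fargues--Scholze parameters. Then every pure tempered packet has an iterated base change all of whose members have an Iwahori-fixed vector. In particular, unless $\bG$ is a torus, no pure supercuspidal representation of $\bG(F)$ is incorrigible.
\end{theorem*}

We do not prove the first theorem unconditionally at bad primes.

The main obstacle in its proof is that base change sees only stable characters. The stable part of a supercuspidal character $\Theta_\rho$ is a combination of irreducible characters with unknown coefficients, in which the types of $\rho$ might cancel. We exclude this by assembling minimal $K$-types into an Euler--Poincar\'e function that has stable orbital integrals and whose trace on $\rho$ is the formal degree (Proposition~\ref{prop:test}). We then lift a surviving type along an unramified extension (Proposition~\ref{prop:unram}). In depth zero this leads to the principal series. In positive depth it preserves the \emph{leading term} of the type. After a preliminary tamely ramified step, the leading term splits over an unramified extension, and a supercuspidal representation cannot have a split leading term.

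Section~\ref{sec:prelims} defines base change and reduces the problem to split simply connected groups. Section~\ref{sec:detect} treats leading terms and the test function, and Section~\ref{sec:tame} proves the main theorem. Section~\ref{sec:wild} treats $\Z_p$-extensions and Harris's conjecture, and closes with connections to other work.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and conventions}

Throughout, $F$ is a finite extension of $\mathbb{Q}_p$, with ring of integers $\oo$, maximal ideal $\pp$, and residue field $k$ of order $q$. We extend its normalized valuation $\val$ to $\overline F$ and put $\overline F_{s:s^+}=\{\val\geq s\}/\{\val>s\}$. For $s\in\mathbb{Q}$ this is a line over $\overline k$ on which $\Gal(\overline F/F)$ acts. We fix a character $\psi$ of $F$ whose kernel contains $\pp$ but not $\oo$, and on a tame extension $E$ we use $\psi\circ\Tr_{E/F}$.

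The group $\bG$ is connected, reductive and quasi-split, and $G=\bG(F)$. We write $\g$ for its Lie algebra, $\buil(G)$ for its building, and $G_{x,r}$, $\g_{x,r}$ for the Moy--Prasad filtrations. Representations are smooth and complex, supercuspidal representations are irreducible, and parabolic induction is normalized.

The bad primes are $2$ outside type $A$, $3$ for the exceptional types, and $5$ for $E_8$. A good prime is \emph{very good} if it does not divide $n$ for any factor of type $A_{n-1}$. A \emph{tower} is a finite sequence of cyclic extensions. Every finite Galois extension of $F$ is the top of a tower.

\subsection{Stable characters and base change}

A \emph{virtual character} is a finite complex linear combination of irreducible characters, viewed as a locally integrable function. It is \emph{stable} if it is constant on strongly regular stable classes. We use three known results.

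\begin{enumerate}
\item[(A1)] A tempered virtual character is \emph{elliptic} in Arthur's sense if and only if its weak constant terms along all proper parabolic subgroups vanish. An elliptic virtual character is determined by its values on the elliptic set \cite{Herb}.
\item[(A2)] Let $\rho$ be unitary and supercuspidal. There is an elliptic virtual character $\Theta^\st_\rho$ whose value at each strongly regular elliptic $\gamma$ is the mean of $\Theta_\rho$ over the conjugacy classes in the stable class of $\gamma$. It is stable \cite[Proposition 3.5 and Theorem 6.1]{Arthur}.
\item[(A3)] Let $E/F$ be cyclic of degree $n$ with generator $\sigma$, and put $N\delta=\delta\sigma(\delta)\cdots\sigma^{n-1}(\delta)$ for $\delta\in\bG(E)$. If $N\delta$ is strongly regular, it determines a stable class in $G$. There are finitely many inequivalent $\sigma$-stable irreducible tempered representations $\Pi$ of $\bG(E)$, and constants $c_\Pi\neq0$, such that
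\begin{equation}\label{eq:shintani}
\Theta_\rho^\st(N\delta)=\sum_\Pi c_\Pi\,\Theta_\Pi(\delta\sigma)
\end{equation}
for all such $\delta$. Here $\Theta_\Pi$ is the character of an extension of $\Pi$ to $\bG(E)\rtimes\langle\sigma\rangle$. This is the spectral transfer theorem \cite[XI.4]{MW} for the base change datum.
\end{enumerate}
Twisted characters are linearly independent, so the set of $\Pi$ in \eqref{eq:shintani} is unique. We fix a generator for each cyclic extension.

\begin{definition}\label{def:bc}
For unitary supercuspidal $\rho$, let $\BC_{E/F}(\rho)$ be the set of $\Pi$ in \eqref{eq:shintani}. We extend this to all supercuspidal $\rho$ by twisting with unramified characters. If $\pi$ is irreducible with cuspidal support $(M,\rho)$, let $\BC_{E/F}(\pi)$ be the set of irreducible subquotients of the representations parabolically induced from members of $\BC_{E/F}(\rho)$. An \emph{iterated base change} of $\pi$ is the last term of a sequence $\pi=\pi_0,\dots,\pi_n$ with $\pi_{i+1}\in\BC_{F_{i+1}/F_i}(\pi_i)$ along a tower.
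\end{definition}

\begin{example}\label{eg:bc}
For a torus, $\BC_{E/F}(\chi)=\{\chi\circ N\}$. For a supercuspidal representation $\rho$ of $\GL(n,F)$ we have $\Theta^\st_\rho=\Theta_\rho$, and $\BC_{E/F}(\rho)$ consists of the Arthur--Clozel lift \cite[Chapter 1, \S6]{AC}. In general, suppose that the stable elliptic virtual characters have a basis supported on disjoint packets, as expected. Then the orthogonality relations show that $\Theta_\rho^\st$ is a multiple of the stable character of the packet of $\rho$, and \eqref{eq:shintani} is the usual identity for its base change.
\end{example}

\begin{lemma}\label{lem:germ}
Let $\rho$ be unitary and supercuspidal, let $\bT$ be an elliptic maximal torus, and let $d\geq1$. There is a topologically unipotent $\gamma_0\in T$ such that $\gamma_0^d$ is strongly regular and $\Theta_\rho^\st(\gamma_0^d)\neq0$. In particular $\BC_{E/F}(\pi)$ is never empty.
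\end{lemma}

\begin{proof}
Fix a small regular $Y$ in the Lie algebra of $T$, and average the local character expansion of $\rho$ over the stable class of $p^{2j}Y$. By homogeneity, $\Theta_\rho^\st(\exp(p^{2j}Y))$ is a polynomial in $|p|^{-j}$ for $j\geq 0$. Its constant term is the coefficient of the zero orbit, which is a nonzero multiple of the formal degree of $\rho$ \cite[\S22]{HC}. So we may take $\gamma_0=\exp(p^{2j}Y/d)$ with $j$ large. For the last claim, take $d=[E:F]$ and note that $N\gamma_0=\gamma_0^d$.
\end{proof}

\subsection{Reduction to simply connected groups}

We call a supercuspidal representation \emph{weakly corrigible} if it has an iterated base change that is not supercuspidal.

\begin{lemma}\label{lem:sc}
Let $\bG$ be split and let $\bG_1$ be an almost simple factor of the simply connected cover $\bG_{\mathrm{sc}}$ of its derived group. Let $\rho$ be a supercuspidal representation of $G$, and $\rho_1$ a constituent of its pullback to $G_1$. If $\rho_1$ is weakly corrigible, then so is $\rho$.
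\end{lemma}

\begin{proof}
We may assume that $\rho$ is unitary. Let $j:\bG_{\mathrm{sc}}\to\bG$ be the natural map. Then $\rho\circ j$ is a sum of finitely many, say $a$, conjugates under $G$ of a supercuspidal representation $\rho'=\rho_1\otimes\rho_2$. The $G_{\mathrm{sc}}$-classes in an elliptic stable class form a torsor under $H^1(F,\bT_{\mathrm{sc}})$, and they map onto the $G$-classes with fibres of equal size. Hence $\Theta^\st_\rho\circ j=a\,\Theta^\st_{\rho'}$ on the elliptic set. Pullback by $j$ commutes with weak constant terms, so the identity holds everywhere by (A1). Likewise $\Theta^\st_{\rho'}=\Theta^\st_{\rho_1}\otimes\Theta^\st_{\rho_2}$.

Now pull \eqref{eq:shintani} back to $\bG_{\mathrm{sc}}(E)$. By linear independence, and because $\BC_{E/F}(\rho_2)\neq\emptyset$, each $\Pi_1\in\BC_{E/F}(\rho_1)$ occurs in the pullback of some $\Pi\in\BC_{E/F}(\rho)$. If $\Pi$ is not supercuspidal we are done. Otherwise $\Pi_1$ is supercuspidal, and we repeat with $(\Pi,\Pi_1)$. Following a sequence that shows $\rho_1$ to be weakly corrigible, we must eventually be in the first case.
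\end{proof}

\begin{proposition}\label{prop:reduce}
Let $\mathcal C$ be a class of irreducible representations of quasi-split groups over finite extensions of $F$. Suppose that $\mathcal C$ is closed under cuspidal support, under $\BC$, and under the passage from $\rho$ to $\rho_1$ in Lemma~\ref{lem:sc}. Suppose also that every supercuspidal representation in $\mathcal C$ of a split, simply connected, almost simple group is weakly corrigible. Then every $\pi\in\mathcal C$ has an iterated base change with an Iwahori-fixed vector, over a field that splits the group.
\end{proposition}

\begin{proof}
We induct on the semisimple rank of $\bM$, where $(M,\rho)$ is the cuspidal support of $\pi$. Base change does not increase this rank, so by Lemma~\ref{lem:germ} we may assume that $\bG$ is split. If $\bM$ is not a torus, then $\rho$ is weakly corrigible by Lemma~\ref{lem:sc}. Some iterated base change of $\pi$ then has its cuspidal support on a proper Levi subgroup of $\bM$, and induction applies. If $\bM$ is a torus, class field theory gives a finite abelian extension $L/F$ such that $\rho\circ N_{L/F}$ is unramified. The iterated base changes of $\pi$ to $L$ are subquotients of an unramified principal series, so they have Iwahori-fixed vectors \cite{Borel}.
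\end{proof}

\section{Detecting types in stable characters}\label{sec:detect}

In this section $\bG$ is split, simply connected and almost simple, and $p$ is very good. We use the Chevalley model over $\oo$ and its standard apartment.

There is a representation $\tau:\bG\to\GL(V)$ over $\oo$ whose trace form $B$ is nondegenerate modulo $\pp$. One takes the standard representation for the classical types and the adjoint representation otherwise \cite[I.5.3]{SS}. Thus $\gl(V)=\g\oplus\g^\perp$ over $\oo$, with an equivariant projection $\pr$ onto $\g$. The annihilator of $\g_{x,s}$ under $\psi\circ B$ is $\g_{x,(-s)^+}$. As in \cite{KV,BKV}, we replace the logarithm by the equivariant map
$$\lambda(g)=\pr(\tau(g)-1).$$

\begin{lemma}\label{lem:log}
For $s>0$, the map $\lambda$ is a bijection $G_{x,s}\to\g_{x,s}$ that induces the Moy--Prasad isomorphism $G_{x,s}/G_{x,s^+}\to\g_{x,s}/\g_{x,s^+}$. If $\gamma\in G$ is regular semisimple and topologically unipotent, then $\lambda(\gamma)$ is regular semisimple with the same centralizer, and $\gamma\in G_{x,s}$ if and only if $\lambda(\gamma)\in\g_{x,s}$.
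\end{lemma}

\begin{proof}
We may take $x$ in the standard apartment. Then $\tau$ and $\pr$ respect the filtrations at $x$, and the claim on graded pieces can be read off on the root subgroups and the torus. For $g\in G_{x,0^+}$ and $h\in G_{x,s}$ we have
$$\lambda(gh)-\lambda(g)-\lambda(h)=\pr\big((\tau(g)-1)(\tau(h)-1)\big)\in\g_{x,s^+}.$$
Bijectivity follows by successive approximation.

Let $\bT$ be the centralizer of $\gamma$, split by $L$. By equivariance $\lambda$ maps $\bT$ into its Lie algebra, and by the first part over $L$ it is injective on $\bT(L)_{0^+}$. No reflection fixes $\gamma$, so none fixes $\lambda(\gamma)$, which is therefore regular. Suppose $\lambda(\gamma)=\lambda(\gamma')$ with $\gamma'\in G_{x,s}$. Then $\gamma'$ centralizes $\lambda(\gamma)$, so $\gamma'\in\bT(L)_{0^+}$ and $\gamma'=\gamma$.
\end{proof}

For $r>0$ and $X\in\g_{x,-r}$, let $\eta_{x,X}$ be the character $g\mapsto\psi(B(X,\lambda(g)))$ of $G_{x,r}/G_{x,r^+}$.

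\subsection{Leading terms}

If all the eigenvalues of $Y\in\g$ on $V$ have valuation at least $s$, we write $\lt_s(Y)$ for the multiset of their images in $\overline F_{s:s^+}$. It depends only on the stable class of $Y$.

\begin{lemma}\label{lem:lt}
Let $Y\in\g_{x,s}$.
\begin{enumerate}
\item[1)] The multiset $\lt_s(Y)$ is defined and depends only on $Y+\g_{x,s^+}$.
\item[2)] If $\lt_s(Y)$ consists of zeros, then $Y+\g_{x,s^+}$ contains a nilpotent element and is contained in $\g_{x',s^+}$ for some $x'\in\buil(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x$ in the standard apartment. In a basis of weight vectors, a matrix entry of $Y$ of weight $\mu$ has valuation at least $s-\mu(x)$. The $d$th coefficient of the characteristic polynomial is a signed sum of products of $d$ entries of total weight zero. So it has valuation at least $ds$, and its class in $\overline F_{ds:ds^+}$ depends only on the coset. This proves (1).

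Grade $V_{\overline k}$ and $\g_{\overline k}$ by $\mathbb{R}/\Z$, placing the weight $\mu$ in degree $\mu(x)$. A uniformizer identifies $\g_{x,s}/\g_{x,s^+}$ with the $k$-points of the piece $\g(s)$. It also identifies the reductive quotient $\sG_x$ with a connected subgroup of $\bG_k$ with Lie algebra $\g(0)$. In the situation of (2), the image $\overline Y$ of $Y$ is a nilpotent homogeneous endomorphism of $V_{\overline k}$. It has a homogeneous Jordan basis, so $\overline k^\times\overline Y$ lies in a single orbit of the group $\mathsf L$ of graded automorphisms of $V_{\overline k}$.

We now use Richardson's argument \cite{Richardson}. Let $Z=\mathsf L\cdot\overline Y\cap\g(s)$. Centralizers in $\mathsf L$ are unit groups of algebras, hence smooth. So the tangent space to $Z$ at any point $y$ lies in
$$[\mathrm{Lie}\,\mathsf L,y]\cap\g=[\g(0)\oplus\g^\perp(0),y]\cap\g=[\g(0),y].$$
Thus every $\sG_x$-orbit in $Z$ is open in $Z$. The connected set $\overline k^\times\overline Y$ therefore lies in one such orbit, whose closure contains $0$.

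By \cite{Kempf}, some $k$-rational cocharacter $\nu$ of $\sG_x$ contracts $\overline Y$ to $0$. After conjugating by $G_{x,0}$, it lies in the standard torus. Then $\overline Y$ lifts to a sum of root vectors of positive weight for $\nu$, and this lift is nilpotent. We take $x'=x+\varepsilon\nu$ with $\varepsilon>0$ small.
\end{proof}

Let $\pi$ be irreducible of depth $r>0$. By \cite[Theorem 5.2]{MP94} and \cite[Theorem 3.5]{MP96}, the number $r$ is rational and $\pi$ contains some $\eta_{x,X}$ with $X\in\g_{x,-r}$. For every such character, the coset $X+\g_{x,(-r)^+}$ has no nilpotent element, and any two of these cosets contain conjugate elements. Conversely, a representation containing $\eta_{x,X}$ for a coset without nilpotent elements has depth $r$. By Lemma~\ref{lem:lt}, the following invariant is well defined and has a nonzero element.

\begin{definition}
The \emph{leading term} of $\pi$ is $\lt(\pi)=\lt_{-r}(X)$. It is \emph{split} if $\Gal(\overline F/F)$ fixes each of its elements.
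\end{definition}

\begin{lemma}\label{lem:split}
Let $Y\in\g$ be regular semisimple. If $\lt_s(Y)$ has a nonzero element and $\Gal(\overline F/F)$ fixes each of its elements, then $Y$ is not elliptic.
\end{lemma}

\begin{proof}
Let $\bT$ be the centralizer of $Y$. The weights of $V$ span a subgroup of $X^*(\bT)$ of index prime to $p$. So $\mu\mapsto d\mu(Y)$ defines a nonzero Galois-equivariant homomorphism $u:X^*(\bT)\to\overline F_{s:s^+}$ whose image is fixed pointwise. As $\bG$ is split, the Galois group acts on $X^*(\bT)$ through the Weyl group, and hence through the stabilizer of $u$.

Since $p$ is not a torsion prime, this stabilizer is generated by the reflections in the roots $\alpha$ with $u(\alpha)=0$ \cite[Theorem 3.14]{Steinberg}. If these roots had full rank, their span would have index prime to the very good prime $p$ in $X^*(\bT)$, forcing $u=0$. So they do not, and the Galois group fixes a nonzero character of $\bT$.
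\end{proof}

\begin{example}
For $\SL(2)$ with $p$ odd, a simple supercuspidal representation has leading term $\{\pm\varpi^{-1/2}\}$ for some uniformizer $\varpi$, and this splits over $F(\sqrt\varpi)$. For $p=2$, an element with eigenvalues $\pm\varpi^{-1/2}$ is still elliptic, but its two eigenvalues have the same Galois-fixed image in $\overline F_{-1/2:(-1/2)^+}$. So Lemma~\ref{lem:split} needs the hypothesis on $p$.
\end{example}

\subsection{A stable test function}

Let $\rho$ be supercuspidal of depth $r\geq0$, with $r\in\frac1b\Z$. Subdivide $\buil(G)$ by the hyperplanes on which an affine root takes a value in $\frac1b\Z$, as in \cite{BKV}. The filtration subgroups and lattices of index $\pm r$ and $(\pm r)^+$ are constant on each open cell $c$. The cells in a fixed closed alcove $\overline C$ represent the $G$-orbits of cells, and the stabilizer $G_c$ fixes $c$ pointwise. We give $\g$ the self-dual measure, and $G$ the Haar measure with $\vol(G_{x,s})=\vol(\g_{x,s})$ for $s>0$.

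If $r=0$, let $e_c\in C_c^\infty(G)$ be the idempotent of the trivial character of $G_{c,0^+}$. If $r>0$, let $e_c$ be the sum of the idempotents of the characters $\eta_{c,X}$ of $G_{c,r}$ with $\lt_{-r}(X)=\lt(\rho)$. Set
$$f_\rho=\sum_{c\subset\overline C}\frac{(-1)^{\dim c}}{\vol(G_c)}\,e_c.$$

\begin{proposition}\label{prop:test}
Let $d(\rho)$ be the formal degree of $\rho$.
\begin{enumerate}
\item[1)] We have $\Theta_\rho^\st(f_\rho)=\Theta_\rho(f_\rho)=d(\rho)$. In particular $\Theta_\rho^\st(e_c)\neq0$ for some $c$.
\item[2)] If $r>0$, then $\lt(\rho)$ is not split.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The trace.} Every character of $G_{c,r}$ in $\rho^{G_{c,r^+}}$ has leading term $\lt(\rho)$ when $r>0$. So in all cases $\rho(e_c)$ is the orthogonal projection onto $\rho^{G_{c,r^+}}$. Let $v$ be a unit vector. Matrix coefficients have compact support, so $\rho(e_c)v=0$ for all but finitely many cells $c$ of $\buil(G)$. By the main theorem of \cite{BKV}, the alternating sums of the idempotents of the groups $G_{c,r^+}$, taken over an exhausting sequence of finite convex subcomplexes, converge to the projector onto depth at most $r$. Hence $\sum_c(-1)^{\dim c}\rho(e_c)v=v$. Pairing with $v$, grouping the cells into orbits and applying Schur orthogonality gives
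$$1=\sum_{c\subset\overline C}\frac{(-1)^{\dim c}}{\vol(G_c)}\int_G\|\rho(e_c)\rho(g)v\|^2\,dg=\frac{\Theta_\rho(f_\rho)}{d(\rho)}.$$

\emph{A function on $\g$.} Let $\Omega$ be the set of $Y\in\g$ for which $\lt_{-r}(Y)$ is defined and, if $r>0$, equals $\lt(\rho)$. Put
$$h=\sum_{c\subset\overline C}\frac{(-1)^{\dim c}}{\vol(G_c)}\,\mathbf 1_{\Omega\cap\g_{c,-r}}.$$
We compute its orbital integrals following Kottwitz \cite[\S2]{KottwitzTam}. They vanish outside $\Omega$, so let $Y\in\Omega$ be regular semisimple with centralizer $T$. The set $\buil_Y=\{x:Y\in\g_{x,-r}\}$ is a convex subcomplex, compact modulo $T$. Choose a discrete cocompact subgroup $\Lambda\cong\Z^a$ of $T$. It acts freely on the cells, and
$$\int_{\Lambda\backslash G}h(\Ad(g^{-1})Y)\,dg=\chi(\Lambda\backslash\buil_Y).$$
The complex $\buil_Y$ is empty or contractible, so this Euler characteristic is zero if $Y$ is not elliptic.

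Suppose that $Y$ is elliptic. By compactness there is a largest $s$ such that $Y\in\g_{x,s}$ for some $x$. By Lemma~\ref{lem:lt}(2), some eigenvalue of $Y$ has valuation exactly $s$. Thus $s\geq-r$, so $\buil_Y$ is nonempty and the integral is $1$.

Call a function \emph{cuspidal} if its non-elliptic regular orbital integrals vanish. Call it \emph{stably cuspidal} if, in addition, its elliptic orbital integrals are constant on stable classes. We have shown that $h$ is stably cuspidal.

The Fourier transform preserves cuspidal functions and is unitary for their elliptic inner product \cite{Wald95}. It also preserves the functions whose stable orbital integrals all vanish \cite[Corollaire 1.6]{Wald97}. Among cuspidal functions, the stably cuspidal ones are the orthogonal complement of these. So $\widehat h$ is stably cuspidal.

\emph{Return to $G$.} Use the kernel $\psi(-B(Y,Z))$. For $r>0$, the transform of the characteristic function of $X+\g_{c,(-r)^+}$ is $\vol(\g_{c,r})^{-1}\psi(-B(X,\cdot))\mathbf 1_{\g_{c,r}}$. The transform of $\mathbf 1_{\g_{c,0}}$ is $\vol(\g_{c,0^+})^{-1}\mathbf 1_{\g_{c,0^+}}$. By Lemma~\ref{lem:log}, we have $f_\rho=\widehat h\circ\lambda$ on the regular semisimple topologically unipotent elements, while $f_\rho$ vanishes off the topologically unipotent set. Since $\lambda$ is equivariant over $\overline F$, it follows that $f_\rho$ is stably cuspidal. The Weyl integration formula now gives $\Theta^\st_\rho(f_\rho)=\Theta_\rho(f_\rho)$, which proves (1).

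If $\lt(\rho)$ were split, $\Omega$ would contain no regular elliptic element, by Lemma~\ref{lem:split}. All regular orbital integrals of $h$ would then vanish, hence also those of $\widehat h$ and $f_\rho$. This contradicts $\Theta_\rho(f_\rho)\neq0$.
\end{proof}

\section{Lifting along tame extensions}\label{sec:tame}

The goal of this section is the following theorem.

\begin{theorem}\label{th:main}
Let $\bG$ be quasi-split and $p$ good for $\bG$. Every irreducible representation of $G$ has an iterated base change with an Iwahori-fixed vector, over a field that splits $\bG$.
\end{theorem}

\subsection{Lifting a single type}

We keep the hypotheses of Section~\ref{sec:detect} in this subsection. Let $E/F$ be unramified of degree $n$, and take the Frobenius $\sigma$ as generator. Fix $x\in\buil(G)$ and $r\geq0$. Write $K$, $K_E$ and $\breve K$ for the Moy--Prasad subgroups of index $(x,r)$ over $F$, over $E$, and over the completed maximal unramified extension.

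By Lang's theorem, each $\delta\in K_E$ can be written as $g^{-1}\sigma(g)$ with $g\in\breve K$. The element
$$\Sh(\delta)=\sigma^n(g)g^{-1}=g(N\delta)g^{-1}$$
is fixed by $\sigma$, and its conjugacy class in $K$ depends only on the $\sigma$-conjugacy class of $\delta$. The next lemma is a form of Kottwitz's argument for unit elements \cite{KottwitzUnit}.

\begin{lemma}\label{lem:sh}
Give $K$ and $K_E$ volume one. For a stable virtual character $\Theta$ and a locally constant class function $\phi$ on $K$,
$$\int_{K_E}\Theta(N\delta)\,\phi(\Sh(\delta))\,d\delta=\int_K\Theta(\gamma)\phi(\gamma)\,d\gamma.$$
\end{lemma}

\begin{proof}
The group $\breve K$ is the inverse limit of its Moy--Prasad quotients, which are the points of connected algebraic groups over $k$. For each of them, $\Sh$ is Shintani's bijection from $\sigma$-conjugacy classes to conjugacy classes. It preserves the orders of centralizers, and hence the normalized measures of classes. So the Haar measures of $K_E$ and $K$ have the same image on the profinite set of conjugacy classes of $K$. Finally, $\Theta(N\delta)=\Theta(\Sh(\delta))$ because $\Theta$ is stable.
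\end{proof}

\begin{proposition}\label{prop:unram}
Let $\rho$ be supercuspidal of depth $r$.
\begin{enumerate}
\item[1)] If $r>0$, then for every unramified $E/F$ some member of $\BC_{E/F}(\rho)$ has depth $r$ and leading term $\lt(\rho)$.
\item[2)] If $r=0$, then for some unramified $E/F$ some member of $\BC_{E/F}(\rho)$ has a nonzero vector fixed by a pro-$p$ Iwahori subgroup. This member is not supercuspidal.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Theta=\Theta_\rho^\st$.

1) Proposition~\ref{prop:test} gives $x$ and $X\in\g_{x,-r}$ with $\lt_{-r}(X)=\lt(\rho)$ and $\int_K\Theta\,\eta_{x,X}^{-1}\neq0$. On the abelian quotient $\bG(E)_{x,r}/\bG(E)_{x,r^+}$ the map $\Sh$ is the norm, which becomes $\Tr_{E/F}$ on the Lie algebra. So $\eta_{x,X}\circ\Sh$ is the character of $K_E$ attached to the same element $X$. By Lemma~\ref{lem:sh} and \eqref{eq:shintani}, some $\Pi\in\BC_{E/F}(\rho)$ contains this character. By Lemma~\ref{lem:lt}(1), the coset of $X$ over $E$ has no nilpotent element. Hence $\Pi$ has depth $r$ and $\lt(\Pi)=\lt(\rho)$.

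2) Proposition~\ref{prop:test} gives $x$ with $\int_{G_{x,0^+}}\Theta\neq0$. Take $K=G_{x,0}$. Its reductive quotient $\sG$ is split over $k$. Let $\sU$ be the unipotent radical of a Borel subgroup over $k$, and for each $w$ in the Weyl group choose a representative $\dot w\in\sG(k)$. Consider the Deligne--Lusztig variety
$$Y_w=\{g\sU\in\sG/\sU: g^{-1}\sigma(g)\in\sU\dot w\sU\}.$$
For $n\geq0$ and $\gamma\in\sG(k)$, let $L_{w,n}(\gamma)$ be the alternating trace of $\gamma^{-1}\sigma^n$ on the compactly supported cohomology of $Y_w$. Inflate $L_{w,n}$ to $K$ and put $a_w(n)=\int_K\Theta L_{w,n}$.

We have $L_{w,0}=\sum_\theta R^\theta_{T_w}$, and the regular character of $\sG(k)$ is a linear combination of these functions \cite[Proposition 7.5]{DL}. So $a_w(0)\neq0$ for some $w$. Since $\sigma$ commutes with $\sG(k)$, we can write $a_w(n)=\sum_ib_i\beta_i^n$ for all $n\geq0$, where the $\beta_i$ are distinct nonzero Frobenius eigenvalues. Hence $a_w(n)\neq0$ for some $n\geq1$. Let $E/F$ have this degree, with residue field $k_E$.

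By the trace formula, $L_{w,n}(\gamma)$ counts the $y\in Y_w$ with $\sigma^n(y)=\gamma y$. Let $\delta=g^{-1}\sigma(g)$ and $\gamma=\Sh(\delta)$. Substituting $y=gy'$, as in \cite{DM}, we find
$$L_{w,n}(\Sh(\delta))=\#\{y'\in\sG(k_E)/\sU(k_E):y'^{-1}\delta\sigma(y')\in\sU\dot w\sU\}.$$
Thus $L_{w,n}\circ\Sh$ is a sum of $\sigma$-conjugates of the characteristic function of $I^+\dot wI^+$. Here $I^+$ is the preimage of $\sU(k_E)$ in $K_E$, a pro-$p$ Iwahori subgroup. By Lemma~\ref{lem:sh} and \eqref{eq:shintani}, this characteristic function has nonzero twisted trace on some $\Pi\in\BC_{E/F}(\rho)$. So $\Pi^{I^+}\neq0$, and the Jacquet module of $\Pi$ for a Borel subgroup is nonzero \cite[\S6]{MP96}.
\end{proof}

\subsection{Lifting in sequence}

A leading term need not split over any unramified extension, so we insert a ramified step. For that step we need only the Galois invariance of the base change.

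\begin{proposition}\label{prop:corrigible}
Let $\bG$ be split, simply connected and almost simple, with $p$ very good. Every supercuspidal representation $\rho$ of $G$ is weakly corrigible, along a tamely ramified tower of length at most three.
\end{proposition}

\begin{proof}
Let $m$ be the prime-to-$p$ part of $(\dim V)!$. Choose an unramified extension $F_1/F$ containing the $m$th roots of unity, and a totally ramified cyclic extension $F_2/F_1$ of degree $m$ with generator $\sigma$. Choose $\rho_1\in\BC_{F_1/F}(\rho)$ and $\rho_2\in\BC_{F_2/F_1}(\rho_1)$. We may assume that both are supercuspidal. If $\rho_2$ has depth zero, we conclude by Proposition~\ref{prop:unram}(2).

Suppose that $\rho_2$ has positive depth. It is $\sigma$-stable, so if it contains $\eta_{x,X}$ then it also contains $\eta_{\sigma x,\sigma X}$. Hence the multiset $\lt(\rho_2)$ is stable under $\Gal(\overline F/F_1)$. The inertia group of $F_1$ acts on the line containing $\lt(\rho_2)$ through a tame character. The order of this character is the size of the orbit of a nonzero element of $\lt(\rho_2)$, which is at most $\dim V$. So the order divides $m$, and the character is trivial on the inertia group of $F_2$.

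Therefore $\lt(\rho_2)$ splits over an unramified extension $F_3/F_2$. By Proposition~\ref{prop:unram}(1), some member of $\BC_{F_3/F_2}(\rho_2)$ has a split leading term. By Proposition~\ref{prop:test}(2), it is not supercuspidal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We apply Proposition~\ref{prop:reduce} to the class of all irreducible representations of groups for which $p$ is good. By Proposition~\ref{prop:corrigible}, only $\SL(n)$ with $p\mid n$ remains. A supercuspidal representation $\rho_1$ of $\SL(n,F)$ occurs in the restriction of a supercuspidal representation $\rho$ of $\GL(n,F)$. By the proof of Lemma~\ref{lem:sc} and Example~\ref{eg:bc}, every member of the nonempty set $\BC_{E/F}(\rho_1)$ occurs in the restriction of the Arthur--Clozel lift of $\rho$. By \cite{Henniart}, the lifts of $\rho$ cease to be supercuspidal along some tower. The constituents of their restrictions then do so as well.
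\end{proof}

\begin{remark}
If $p$ does not divide the order of the Weyl group, Henniart's theorem is not used. If moreover $\bG$ splits over a tame extension, the proof reaches the principal series along a tamely ramified tower.
\end{remark}

\section{Lifting along wild extensions}\label{sec:wild}

From now on $p$ is arbitrary.

\subsection{Bounding the depth in a $\Z_p$-extension}

Let $F_\infty/F$ be a totally ramified $\Z_p$-extension, with layers $F_n$ of degree $p^n$. Write $\oo_n$ for the ring of integers of $F_n$ and $\pp_n$ for its maximal ideal. For split $\bG$, let $K_m(F_n)$ be the kernel of $\bG(\oo_n)\to\bG(\oo_n/\pp_n^m)$.

\begin{theorem}\label{th:bounded}
Let $\bG$ be split and simply connected, and let $\rho$ be a supercuspidal representation of $G$. There is an integer $m$ such that, for every $n$, some member of $\BC_{F_n/F}(\rho)$ has a nonzero $K_m(F_n)$-fixed vector.
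\end{theorem}

The proof rests on a matrix version of the usual estimate for norms.

\begin{lemma}\label{lem:norm}
For each $c\geq1$ there is an $m\geq1$ with the following property. For all $n$, if $A$ and $A'$ are square matrices over $\oo_n$ that are congruent modulo $\pp_n^m$, then $\tr(NA)\equiv\tr(NA')\pmod{\pp^c}$.
\end{lemma}

\begin{proof}
By class field theory, the upper ramification groups of $\Gal(F_\infty/F)$ are open. This has two consequences \cite[Chapters III--V]{Serre}. First, the valuation of the different of $F_a/F$ tends to infinity, so there is an $a_0$ with $\Tr_{F_a/F}(\oo_a)\subset\pp^c$ for all $a\geq a_0$.

Second, put $b=cp^{a_0}$. The values at $b$ of the Herbrand functions $\psi_{F_n/F_a}$, for $a<a_0$ and $n\geq a$, are bounded by some integer $M$. Hence $N_{F_n/F_a}(1+\pp_n^M)\subset1+\pp_a^b$. Set $m=M+b$, and let $w,w'\in\oo_n$ be congruent modulo $\pp_n^m$. Either both lie in $\pp_n^b$, or $w'/w\in1+\pp_n^M$. In both cases
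\begin{equation}\label{eq:norm}
N_{F_n/F_a}(w)\equiv N_{F_n/F_a}(w')\pmod{\pp^c\oo_a}\qquad(a<a_0).
\end{equation}

Now expand the trace as
$$\tr(NA)=\sum_i\ \prod_{j\in\Z/p^n}\sigma^j(A_{i(j),i(j+1)}),$$
where $i$ runs over the maps from $\Z/p^n$ to the set of row indices. Translating $i$ acts on its term by a power of $\sigma$. If $i$ has exact period $p^a$, the sum over its orbit is therefore
$$\Tr_{F_a/F}\,N_{F_n/F_a}(w_i),\qquad w_i=\prod_{j=0}^{p^a-1}\sigma^j(A_{i(j),i(j+1)}).$$
For $a\geq a_0$ this lies in $\pp^c$. For $a<a_0$, \eqref{eq:norm} shows that it is unchanged modulo $\pp^c$ when $A$ is replaced by $A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded}]
Let $\bT$ be an elliptic maximal torus, split by a Galois extension of degree $d$. With $\Gamma=\Gal(F_n/F)$, there is an exact sequence
$$H^1(F_n,\bT)^\Gamma\longrightarrow H^2(\Gamma,\bT(F_n))\longrightarrow H^2(F,\bT).$$
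The first group is killed by $d$. The last vanishes by Tate--Nakayama duality, as $\bT$ is anisotropic. The middle group is $T/N(\bT(F_n))$. So every $d$th power in $T$ is a norm from every $F_n$. By Lemma~\ref{lem:germ} we may fix such a power $\gamma$ that is strongly regular and topologically unipotent, with $\Theta^\st_\rho(\gamma)\neq0$.

The characters $\chi_1,\dots,\chi_l$ of the fundamental representations separate the regular semisimple stable classes and define a submersion at $\gamma$. So there is a $c$ with the following property: any $\gamma'\in G$ with $\chi_i(\gamma')\equiv\chi_i(\gamma)\pmod{\pp^c}$ for all $i$ is strongly regular and satisfies $\Theta^\st_\rho(\gamma')=\Theta^\st_\rho(\gamma)$. Let $m$ be given by Lemma~\ref{lem:norm}. It does not depend on $n$.

Write $\gamma=N\delta$ with $\delta\in\bT(F_n)$. Since $(\delta\sigma)^{p^n}=\gamma$, the element $\delta\sigma$ generates a pro-$p$ subgroup of $\bG(F_n)\rtimes\Gamma$. This subgroup fixes a point of the building. The number of alcoves whose closure contains that point is $1$ modulo $p$, so the subgroup stabilizes an alcove. As $\sigma$ stabilizes the standard alcove, some $\sigma$-conjugate $\delta'$ of $\delta$ lies in the standard Iwahori subgroup, hence in $\bG(\oo_n)$.

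Apply Lemma~\ref{lem:norm} to integral models of the fundamental representations. It shows that $\Theta^\st_\rho\circ N$ has the constant nonzero value $\Theta^\st_\rho(\gamma)$ on $K_m(F_n)\delta'$. Integrating \eqref{eq:shintani} over this coset, we find a $\Pi$ with $\Pi^{K_m(F_n)}\neq0$.
\end{proof}

\subsection{Passing to characteristic $p$}

Let $\varphi_\pi$ denote the Fargues--Scholze parameter of $\pi$ \cite{FS}. It is independent of the auxiliary prime $\ell$, and it is defined over $\overline{\mathbb{Q}}$ when $\pi$ is \cite{Scholze2025}. It is compatible with twists, central characters, products, pullback to the simply connected cover and parabolic induction \cite[Theorem I.9.6]{FS}. We call $\pi$ \emph{pure} if the eigenvalues of Frobenius on $\mathrm{Lie}(\widehat G)$ under $\varphi_\pi$ are algebraic numbers all of whose conjugates have absolute value one.

We need two results about $F^\flat=k((t))$ and a split simply connected group $\bG\neq1$.
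\begin{enumerate}
\item[(C1)] If $q>5$, then no pure supercuspidal representation of $\bG(F^\flat)$ has an unramified parameter. For compactly induced representations and Genestier--Lafforgue parameters this is \cite[Theorem 1.2]{GHS}. All supercuspidal representations are compactly induced \cite[Theorem 1.1]{Nie}, and the two parametrizations agree \cite{LH1}.
\item[(C2)] Fix $m\geq1$, and let $F'$ be a $p$-adic field with an isomorphism $\oo_{F'}/\pp_{F'}^e\cong k[t]/t^e$. For large $e$, matching double cosets identifies the $K_m$-Hecke algebras of $\bG(F')$ and $\bG(F^\flat)$ \cite{Kazhdan}. Fix also a large prime $\ell$. For $e$ large in terms of $m$ and $\ell$, corresponding irreducible $\overline{\mathbb{F}}_\ell$-representations have parameters that correspond under Deligne's isomorphism of truncated Weil groups \cite{LH2}.
\end{enumerate}

The next theorem depends on the following expected compatibility, which we do not prove.
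\begin{enumerate}
\item[(FS)] For quasi-split groups over finite extensions $F'$ of $F$, if $\rho$ is supercuspidal and $\Pi\in\BC_{E/F'}(\rho)$, then $\varphi_\Pi=\varphi_\rho|_{W_E}$.
\end{enumerate}

\begin{theorem}\label{th:allp}
Assume \textup{(FS)}. For any $p$ and any quasi-split $\bG$, every pure irreducible representation of $G$ has an iterated base change with an Iwahori-fixed vector, over a field that splits $\bG$.
\end{theorem}

\begin{proof}
The pure representations have the closure properties required in Proposition~\ref{prop:reduce}. So let $\bG$ be split, simply connected and almost simple. Suppose that a pure supercuspidal representation $\rho$ is not weakly corrigible. Then all its iterated base changes are supercuspidal. Replacing $\rho$ by one of them, we may assume by (FS) that $q>5$ and that $\varphi_\rho$ is unramified. Let $s\in\widehat G(\overline{\mathbb{Q}})$ be the image of Frobenius.

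Choose $F_\infty/F$ as above. Theorem~\ref{th:bounded} gives $m$ and representations $\rho_n\in\BC_{F_n/F}(\rho)$ with $K_m(F_n)$-fixed vectors. Each $\rho_n$ is supercuspidal, and its parameter is unramified with Frobenius $s$.

A uniformizer identifies $\oo_n/p\oo_n$ with $k[t]/t^{e_n}$, where $e_n\to\infty$. So for large $n$ the representation $\rho_n$ corresponds to an irreducible representation of $\bG(F^\flat)$ with $K_m$-fixed vectors. The latter is supercuspidal, because its $K_m$-biinvariant matrix coefficients are supported on finitely many double cosets. There are only finitely many such representations, so one of them, $\rho^\flat$, arises for infinitely many $n$.

Fix $w\in W_{F^\flat}$ of degree $j$, a large prime $\ell$, and a place of $\overline{\mathbb{Q}}$ above $\ell$. Choose one of these $n$ so large that (C2) applies. The common Hecke module of $\rho_n$ and $\rho^\flat$ has an $\ell$-adic lattice, since it embeds in the Hecke algebra. A simple constituent of its reduction gives a pair of corresponding $\overline{\mathbb{F}}_\ell$-representations. The excursion operators are integral, so their parameters are the semisimplified reductions of $\varphi_{\rho_n}$ and $\varphi_{\rho^\flat}$. By (C2),
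$$\tr\Ad(\varphi_{\rho^\flat}(w))\equiv\tr\Ad(s^j)$$
at our place. Both sides are algebraic numbers independent of $\ell$, so they are equal. As $\widehat G$ is adjoint, $\varphi_{\rho^\flat}$ is unramified, and its Frobenius eigenvalues are those of $\Ad(s)$. Thus $\rho^\flat$ is pure with unramified parameter, contrary to (C1).
\end{proof}

\subsection{Harris's conjecture}

The statement of the conjecture presupposes packets and base change maps between them. We list the properties that we use.

\begin{definition}\label{def:theory}
A \emph{theory of stable base change} consists of a partition into packets of the irreducible tempered representations of each quasi-split group over each finite extension $F'/F$, together with maps $\bc_{E/F'}$ on packets for cyclic $E/F'$, such that:
\begin{enumerate}
\item[B1)] the constituents of a unitary principal series form a packet;
\item[B2)] if $\pi$ lies in the packet $\Phi$ and has unitary cuspidal support, then $\BC_{E/F'}(\pi)\subset\bc_{E/F'}(\Phi)$;
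\item[B3)] purity is constant on packets and is preserved by $\bc_{E/F'}$.
\end{enumerate}
It is \emph{compatible with Fargues--Scholze parameters} if these are constant on packets and $\bc_{E/F'}$ restricts them to $W_E$.
\end{definition}

Condition (B2) expresses Shintani's identity and compatibility with parabolic induction (see Example~\ref{eg:bc}). Compatibility with parameters implies (B3), and together with (B2) it implies (FS).

\begin{theorem}\label{th:harris}
Suppose given a theory of stable base change, and let $\bG$ be quasi-split. If $p$ is bad for $\bG$, suppose that the theory is compatible with Fargues--Scholze parameters. Then for every pure packet $\Phi$ there is a tower along which the base change of $\Phi$ consists of the constituents of a unitary unramified principal series. All its members have Iwahori-fixed vectors, and none is supercuspidal unless $\bG$ is a torus.
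\end{theorem}

\begin{proof}
We first check that a pure tempered representation $\pi$ has unitary cuspidal support $(M,\rho)$. By purity, the hyperbolic part of the image of Frobenius under $\varphi_\pi$ is central in $\widehat G$. By compatibility with parabolic induction and central characters, $\rho$ is therefore unitary up to a twist by a positive character of $G$. That character is trivial, because $\pi$ has unitary central character.

Take $\pi_0\in\Phi$, and let $\pi_0,\dots,\pi_n$ be a sequence given by Theorem~\ref{th:main} or Theorem~\ref{th:allp}. By (B2), (B3) and induction, each $\pi_i$ lies in the base change of $\Phi$ to $F_i$, is pure, and has unitary cuspidal support. The last one also has an Iwahori-fixed vector, so it is a constituent of a unitary unramified principal series. The theorem follows from (B1) and \cite{Borel}.
\end{proof}

\subsection{Relations to other constructions}

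The leading term is a coarse form of the parameter that Chen, DeBacker and Tsai attach to a Moy--Prasad type \cite{CDT}. For a Kim--Yu type it records the deepest layer of the semisimple character. The proof of Proposition~\ref{prop:unram}(1) shows that such a layer, composed with the norm, occurs in the unramified base change. This is the part of the prediction of \cite{BourgeoisNevins} that we needed, and it holds even when $p$ divides the degree.

The stability argument in Proposition~\ref{prop:test} adapts the proof in \cite{BKV} that the depth projector is stable. Adler and Lansky \cite{AL} described depth-zero base change for $\mathrm U(2,1)$ explicitly in terms of Shintani lifts. Cotner and Feng \cite{CF} use a different, modular notion of base change to study the Fargues--Scholze parameters of Yu's representations.

\end{document}
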